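\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newenvironment{rem}{\begin{remark}\rm}{\end{remark}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\title[Geometric permutations and enclosing cylinders]
{Sharp bounds for geometric permutations and enclosing cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that the maximum number of geometric permutations of $n$ pairwise
disjoint convex sets in Euclidean space $\E^d$ is $\Theta(n^{2d-3})$ for every
fixed $d \ge 3$. The previous bounds were $\Omega(n^{d-1})$ and
$O(n^{2d-3}\log n)$. The lower bound comes from an explicit construction along
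a hyperbolic paraboloid, and the upper bound from a reduction to planar
sections. Moreover, we construct $n$ congruent balls in $\E^3$ whose line
transversals form $\Omega(n^3)$ connected components. Thus $n$ points can have
$\Omega(n^3)$ locally smallest enclosing cylinders, and the near-cubic bound of
Agarwal, Aronov, and Sharir on the line transversals of balls is almost tight
even for equal radii.
\end{abstract}

\maketitle

\section{Introduction}

Line transversals, i.e., lines meeting every member of a family of convex sets,
are a classical subject of convex and discrete geometry (see
\cite{holmsen-wenger}). They also underlie several optimization problems. In
particular, a cylinder of radius $r$ encloses a point set if and only if its
axis is a transversal of the balls of radius $r$ around the points. Brandenberg
and Theobald \cite{brandenberg-theobald} used continuous motions of such
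transversals to reduce smallest enclosing cylinders in $\E^3$ to circumscribing
ones, and they bounded the number of locally extreme circumscribing cylinders of
a simplex. For a large family, the corresponding basic question is how many
essentially different transversals it can have.

For disjoint sets, transversals are distinguished by the order in which they
meet the sets. Katchalski, Lewis, and Zaks \cite{klz} introduced these
\emph{geometric permutations} in 1985. Let $g_d(n)$ denote their maximum number
for $n$ pairwise disjoint convex sets in $\E^d$. In the plane, $g_2(n) = 2n-2$
for $n \ge 4$ \cite{edelsbrunner-sharir,klz}. For $d \ge 3$ the order of
magnitude has remained open. Katchalski, Lewis, and Liu \cite{kll} proved
$g_d(n) = \Omega(n^{d-1})$. Wenger \cite{wenger} proved $g_d(n) = O(n^{2d-2})$,
and Rubin, Kaplan, and Sharir \cite{rks} improved this to
$O(n^{2d-3} \log n)$. The lower bound has commonly been expected to be the true
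order, and it is the true order for balls \cite{sms} and for fat convex sets
\cite{katz-varadarajan}.

For intersecting sets, one studies the space of transversals itself. Agarwal,
Aronov, and Sharir \cite{aas} showed that for $n$ balls in $\E^3$ this space has
combinatorial complexity $O(n^{3+\varepsilon})$ for every $\varepsilon>0$, and
they derived a near-cubic algorithm for smallest enclosing cylinders (see also
\cite{ssty}). Their cubic lower bound uses balls of different radii. For
congruent balls, which is the case arising from enclosing cylinders of points,
to our knowledge only a quadratic lower bound was known.

Here, we determine the order of $g_d(n)$ in every dimension. Namely,
\[
  g_d(n) \ = \ \Theta(n^{2d-3}) \, .
\]
Thus the expected bound fails for every $d \ge 3$, and the logarithm in the
bound of \cite{rks} can be removed. We also show that the transversals of $n$
congruent balls in $\E^3$ can have $\Omega(n^3)$ connected components. The two
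constructions rest on the same observation. A single parameter of the direction
of a line can distinguish quadratically many transversals, provided that the
position of the line varies along with it.

In Section~\ref{se:prelim} we state the results precisely.
Section~\ref{se:three} contains the constructions in $\E^3$. Then, in
Section~\ref{se:higher}, we iterate the first of them on different scales and
gain a factor of order $n^2$ with each new dimension. The matching upper bound
is proved in Section~\ref{se:upper}. As in \cite{wenger}, we encode a geometric
permutation by the signs of separating hyperplanes, and as in \cite{rks}, we
pass to the planes in which $d-2$ of these hyperplanes intersect. The new
ingredients are a linear bound for certain moves of a single set within such a
plane, and a random ordering of the pairs of sets which reduces the whole count
to these moves.

\section{Preliminaries and background}\label{se:prelim}

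\subsection{Line transversals and geometric permutations}

We write $\E^d$ for $\R^d$ with the scalar product $x \cdot y$ and the norm
$\|x\|$, and we set $[n] := \{1,\ldots,n\}$. Constants in the $O$-, $\Omega$-,
and $\Theta$-notation may depend on $d$.

Let $K_1, \ldots, K_n \subset \E^d$ be pairwise disjoint convex sets. An
oriented line transversal meets them in disjoint intervals and therefore induces
a linear order on $[n]$. A \emph{geometric permutation} is the pair consisting
of such an order and its reverse. Our main result is the following.

\begin{thm}\label{th:main}
Let $d \ge 3$, $n \ge 2d-3$, and $N := \binom{n}{2}$. Then
\[
  \frac12 \left\lfloor \frac{n}{2d-3} \right\rfloor^{2d-3}
  \ \le \ g_d(n) \ \le \
  \bigl( (2d+4)n + 1 \bigr) \binom{N}{d-2} + \sum_{i=0}^{d-3} \binom{N}{i} \, .
\]
In particular, $g_d(n) = \Theta(n^{2d-3})$ for every fixed $d$.
\end{thm}

\begin{rem}
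Sharir and Smorodinsky \cite{sharir-smorodinsky} conjectured that $n$ disjoint
convex bodies have only $O(n)$ pairs of neighbors in their geometric
permutations, and they showed that this would imply $g_d(n) = O(n^{d-1})$. By
Theorem~\ref{th:main}, their conjecture fails for every $d \ge 3$.
\end{rem}

\subsection{Line transversals and enclosing cylinders}

For a finite set $\mathcal{P} \subset \E^3$ and a line $\ell$, let
\[
  \rho_{\mathcal{P}}(\ell) \ := \ \max_{p \in \mathcal{P}} \dist(p,\ell)
\]
be the radius of the smallest cylinder with axis $\ell$ that encloses
$\mathcal{P}$. We call this cylinder \emph{locally smallest} if $\ell$ is a local
minimizer of $\rho_{\mathcal{P}}$ on the four-dimensional manifold of lines. The
transversals of the unit balls centered at the points of $\mathcal{P}$ form the
set
\[
  \mathcal{T}(\mathcal{P}) \ := \ \{ \ell \, : \, \rho_{\mathcal{P}}(\ell) \le 1 \} \, .
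\]

\begin{thm}\label{th:cylinders}
For every $k \ge 2$ there is a set $\mathcal{P}$ of $3k+2$ points in $\E^3$ such
that $\mathcal{T}(\mathcal{P})$ has at least $k^3-k$ connected components, each
containing the axis of a locally smallest enclosing cylinder of $\mathcal{P}$.
\end{thm}

By the upper bound in \cite{aas}, the exponent $3$ for the number of components
is best possible.

\subsection{Two elementary tools}

\begin{lemma}\label{le:orthant}
A convex set $C \subset \R^k$ which meets all $2^k$ open orthants contains the
origin.
\end{lemma}

\begin{proof}
Otherwise there is $w \neq 0$ with $w \cdot y \ge 0$ for all $y \in C$. But $C$
contains a point $y$ with $w_i y_i < 0$ whenever $w_i \neq 0$.
\end{proof}

The second tool is the standard bound for Davenport--Schinzel sequences of
order~2 (see \cite[Chapter~1]{sharir-agarwal}).

\begin{prop}\label{pr:ds}
If a sequence over $m$ symbols has no subsequence $a,b,a,b$ with $a \neq b$, then
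there are at most $2m-2$ places where two consecutive entries differ.
\end{prop}

\section{Families with many line transversals in $\E^3$}\label{se:three}

\subsection{Polygons along a saddle}

We use coordinates $(t,y,z)$ and consider the hyperbolic paraboloid $z = ty$.
Placing objects close to this surface is a familiar device for lower bounds
(see, e.g., \cite{chazelle}). The surface contains the lines
\[
  L_s \ := \ \{ (t, s, st) \, : \, t \in \R \} \, ,
\]
which we orient by increasing $t$. All of them are parallel to one plane.
Nevertheless, they can induce quadratically many orders.

\begin{lemma}\label{le:saddle}
For every $k \ge 1$ there are $2k$ pairwise disjoint compact convex sets in the
halfspace $t > 0$ such that each of the lines $L_1, \ldots, L_{k^2}$ meets all
their interiors, and these lines induce $k^2$ different orders.
\end{lemma}

\begin{proof}
For $i,j \in [k]$ let $a_i := 2k^2 + 2k(i-1)$ and $b_j := 2k^2 - 2j + 1$, and
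define the polygons
\begin{eqnarray*}
  P_i & := & \conv \{ (a_i - s, \, s, \, s(a_i - s)) \, : \, s \in [k^2] \} \, , \\
  Q_j & := & \conv \{ (b_j + s, \, s, \, s(b_j + s)) \, : \, s \in [k^2] \} \, .
\end{eqnarray*}
They lie in the halfspace $t>0$, and each of them has a vertex on every $L_s$.

The $P_i$ lie in the distinct parallel planes $t+y = a_i$, and the $Q_j$ lie in
the distinct parallel planes $t-y = b_j$. So for disjointness it suffices to
consider a pair $P_i$, $Q_j$. At the convex combination of the vertices of $P_i$
with weights $\mu_s$ we have
\[
  z - ty \ = \ \Bigl( \sum_s \mu_s s \Bigr)^2 - \sum_s \mu_s s^2 \ \le \ 0 \, ,
\]
with equality only at a vertex. On $Q_j$ the same computation gives the opposite
sign. Hence, a common point of $P_i$ and $Q_j$ would be a vertex, and its
$y$-coordinate would be an integer. However, the two planes meet at
\[
  y \ = \ \frac{a_i - b_j}{2} \ = \ k(i-1) + j - \frac12 \, .
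\]

On $L_s$, the polygon $Q_j$ precedes $P_i$ if and only if $b_j + s < a_i - s$,
i.e., if and only if $s < k(i-1)+j$. This holds for exactly $k^2 - s$ pairs
$(i,j)$, so the orders are different. Finally, we replace the polygons by
sufficiently small closed neighborhoods.
\end{proof}

In this construction the slope of the lines in the $y$-direction is still
unused. In Section~\ref{se:higher} it will supply another factor $k$.

\subsection{Congruent balls}

The polygons above have many vertices, so balls require a different
construction. We first describe a system of inequalities with many components,
and then we realize it as a limit of transversality conditions. The zigzag
pattern in the first three rows below is of the kind that produces large shadows
of deformed products of polygons \cite{amenta-ziegler}.

Let $k \ge 2$, and consider the following $3k+2$ inequalities in
$(u,v,x,y) \in \R^4$:
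\begin{align}
  (x - jk)^2 - u & \ \ge \ 0 \, , && 0 \le j \le k, \ j \text{ even}, \label{eq:sysa} \\
  (x - jk)^2 + 2kv - k^2 - u & \ \ge \ 0 \, , && 0 \le j \le k, \ j \text{ odd}, \label{eq:sysb} \\
  u - (2l+1) v + l(l+1) + \tfrac18 & \ \ge \ 0 \, , && 0 \le l \le k-1, \label{eq:sysc} \\
  (y - i - \tfrac12)^2 - \tfrac18 & \ \ge \ 0 \, , && 0 \le i \le k. \label{eq:sysd}
\end{align}
For $x_0 \in [k^2-1]$ and $y_0 \in [k]$, let $\mathcal{Q}(x_0,y_0)$ be the box
given by
\[
  |u| \le k^2+1 \, , \quad |v| \le k^2+1 \, , \quad
  |x - x_0| \le \tfrac12 \, , \quad |y - y_0| \le \tfrac12 \, .
\]
These $k^3-k$ boxes have pairwise disjoint interiors.

\begin{lemma}\label{le:boxes}
Each box $\mathcal{Q}(x_0,y_0)$ contains a point which satisfies all of
\eqref{eq:sysa}--\eqref{eq:sysd} strictly, and no point of its boundary satisfies
all of them.
\end{lemma}

\begin{proof}
For $x \in [0,k^2]$ let $\tau \in [0,k]$ be the distance from $x$ to the nearest
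even multiple of $k$. The nearest odd multiple has distance $k - \tau$, and both
distances are attained by multiples $jk$ with $0 \le j \le k$. Hence,
\eqref{eq:sysa} and \eqref{eq:sysb} together are equivalent to
\begin{equation}\label{eq:zigzag}
  u \ \le \ \tau^2 \qquad \text{and} \qquad u \ \le \ \tau^2 + 2k(v - \tau) \, .
\end{equation}
For $x = x_0$ the number $\tau$ is an integer. At the point
$(\tau^2 - \frac1{16}, \tau, x_0, y_0)$ the left side of \eqref{eq:sysc} equals
$(\tau - l)(\tau - l - 1) + \frac1{16} > 0$, and the other inequalities are
strict as well.

Now consider any solution in the box. By \eqref{eq:sysd}, $y \neq y_0 \pm \frac12$.
If $x = x_0 \pm \frac12$ then $\tau = l + \frac12$ for some $0 \le l \le k-1$,
and \eqref{eq:sysc} reads
\[
  u \ \ge \ \tau^2 + 2 \tau (v - \tau) + \tfrac18 \, .
\]
This contradicts the combination of the inequalities \eqref{eq:zigzag} with
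weights $1 - \tau/k$ and $\tau/k$. Finally, \eqref{eq:zigzag} and the case $l=0$
of \eqref{eq:sysc} give $v - \frac18 \le u \le \min \{ k^2, 2kv \}$. Therefore
$-\frac18 \le v \le k^2 + \frac18$ and $-\frac14 \le u \le k^2$, so the solution
is an interior point of the box.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cylinders}]
For $a,b \in \E^2$, the squared distance from a point $p = (q,z) \in \E^2 \times \R$
to the line $\ell = \{ (a + sb, s) : s \in \R \}$ is
\begin{equation}\label{eq:distance}
  \dist(p,\ell)^2 \ = \ \|w\|^2 - \frac{(b \cdot w)^2}{1 + \|b\|^2} \, ,
  \qquad w := q - a - zb \, .
\end{equation}
For a small $\varepsilon > 0$ we set $\alpha := x^2/2 - u$ and
\[
  a \ = \ (\varepsilon^8 \alpha, \, \varepsilon^5 v) \, , \qquad
  b \ = \ (\varepsilon^4 x, \, \varepsilon^2 y) \, .
\]
This identifies $\R^4$ homeomorphically with an open set of lines. All error
terms below are uniform on the union of the boxes.

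First let $\sigma \in \{-1,1\}$ and $\theta, \zeta, \gamma \in \R$ be fixed, and let
\[
  p \ = \ \bigl( \sigma \sqrt{1 - \varepsilon^6 \theta^2 + \varepsilon^8 \gamma}, \
  \varepsilon^3 \theta, \ \varepsilon^4 \zeta \bigr) \, .
\]
Then
\begin{eqnarray*}
  w_1^2 & = & 1 - \varepsilon^6 \theta^2 + \varepsilon^8 \gamma
     - 2 \sigma \varepsilon^8 (\alpha + \zeta x) + O(\varepsilon^9) \, , \\
  w_2^2 & = & \varepsilon^6 \theta^2 - 2 \varepsilon^8 \theta v + O(\varepsilon^9) \, , \\
  b \cdot w & = & \sigma \varepsilon^4 x + O(\varepsilon^5) \, ,
\end{eqnarray*}
and \eqref{eq:distance} yields
\begin{equation}\label{eq:limit1}
  \frac{1 - \dist(p,\ell)^2}{2\varepsilon^8} \ = \
  \frac{x^2}{2} + \sigma \alpha + \sigma \zeta x + \theta v - \frac{\gamma}{2}
  + O(\varepsilon) \, .
\end{equation}
Here $x^2/2 + \sigma \alpha$ equals $x^2 - u$ for $\sigma = 1$ and $u$ for
$\sigma = -1$, and the remaining terms form an arbitrary affine function of
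$(v,x)$. Hence, each left side in \eqref{eq:sysa}--\eqref{eq:sysc} is the limit
of \eqref{eq:limit1} for a suitable choice of the parameters.

Next let $p = (0, \sqrt{1 + \varepsilon^4 \gamma}, \varepsilon^2 \zeta)$. Then
$w_1 = O(\varepsilon^6)$,
$w_2^2 = 1 + \varepsilon^4 (\gamma - 2 \zeta y) + O(\varepsilon^5)$, and
$b \cdot w = \varepsilon^2 y + O(\varepsilon^6)$, so that
\[
  \frac{1 - \dist(p,\ell)^2}{\varepsilon^4} \ = \ y^2 + 2 \zeta y - \gamma + O(\varepsilon) \, .
\]
This provides the left sides in \eqref{eq:sysd}.

Let $\mathcal{P}$ consist of the $3k+2$ points obtained in this way. By
Lemma~\ref{le:boxes} and compactness, for sufficiently small $\varepsilon$ we
have $\rho_{\mathcal{P}} > 1$ on the boundary of each box and
$\rho_{\mathcal{P}} < 1$ at some point of it. Thus $\rho_{\mathcal{P}}$ attains
its minimum over the box at an interior point. This point is a local minimizer,
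it belongs to $\mathcal{T}(\mathcal{P})$, and its component in
$\mathcal{T}(\mathcal{P})$ cannot leave the interior of the box.
\end{proof}

\section{Geometric permutations in higher dimensions}\label{se:higher}

We now prove the lower bound in Theorem~\ref{th:main}. The idea is to insert a
very small copy of the family from Lemma~\ref{le:saddle} into an empty region
through which all previously constructed transversals pass. Choosing among the
lines $L_s$ then requires only a tiny translation of an old transversal and a
slope in a new coordinate. Neither affects the order of the old sets.
Property~(ii) below keeps such a region available.

\begin{lemma}\label{le:induction}
Let $d \ge 2$ and $k \ge 1$. There are $(2d-3)k$ pairwise disjoint compact convex
sets in $\E^d$ and $k^{2d-3}$ lines, each crossing the hyperplane $x_1 = 0$ in a
single point and oriented by increasing $x_1$, with the following properties.
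\begin{enumerate}
\item[(i)] Every line meets the interior of every set, and the lines induce
  pairwise different orders.
\item[(ii)] The convex hull $Z$ of the crossing points is contained in
  $\{x_1 = x_d = 0\}$ and is disjoint from all the sets.
\end{enumerate}
\end{lemma}

\begin{proof}
For $d=2$ we use nested segments, similar to the known planar examples. For
$j \in [k]$ let $c_j := (3k)^j$ and
\[
  W_j \ := \ \{ (t, \, (j - \tfrac12) t + c_j) \, : \, |t| \le 2 c_j \} \, .
\]
These segments avoid the origin. They are pairwise disjoint, since for $i<j$ the
function $x_2 - (j - \frac12) x_1$ is smaller than $2k c_i < c_j$ on $W_i$. For
$s \in [k]$, the line $x_2 = s x_1$ meets $W_j$ at $t_j = c_j/(s - j + \frac12)$,
and $c_j/k \le |t_j| \le 2c_j$. For $j \ge 2$ this gives $|t_j| > |t_1|$, so $W_j$
precedes $W_1$ if and only if $j > s$. Hence, the $k$ orders are different. Small
closed neighborhoods of the segments satisfy (i) and (ii) with $Z = \{0\}$.

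Now assume the statement for $\E^d$, and write $\E^{d+1} = \E^d \times \R$ with
last coordinate $z$. Choose a compact convex neighborhood $U$ of $Z$ in $\E^d$
which is disjoint from the old sets. Each old line has the form
$\ell(t) = u + tv$ with $u \in Z$ and $v_1 = 1$. For $s \in [k^2]$ and a small
$\varepsilon > 0$ we define the new line
\[
  \ell_s(t) \ := \ \bigl( u + \varepsilon s e_d + t v, \ s t / \varepsilon^2 \bigr) \, ,
\]
where $e_d$ is the $d$-th unit vector. The new sets are of two kinds. Each old
set $K$ is replaced by $K \times [-M,M]$ with $M$ large. Each of the $2k$ sets $C$
from Lemma~\ref{le:saddle} gives the compact convex set
\[
  C' \ := \ \Phi^{-1}(C) \cap (U \times \R) \, , \qquad \text{where} \quad
  \Phi(x,z) := (x_1/\varepsilon^2, \, x_d/\varepsilon, \, z) \, .
\]
By the choice of $U$, all these sets are pairwise disjoint.

The projection of $\ell_s$ to $\E^d$ is a translate of $\ell$ by
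$\varepsilon s e_d$. Hence, if $\varepsilon$ is small and then $M$ is chosen large
enough, $\ell_s$ meets the interiors of the sets of the first kind, in the order
induced by $\ell$. Further, since $u_1 = u_d = 0$,
\[
  \Phi(\ell_s(\varepsilon^2 \tau)) \ = \ (\tau, \ s + \varepsilon v_d \tau, \ s \tau) \, .
\]
For fixed $\tau$ and $\varepsilon \to 0$, this point tends to the point
$(\tau, s, s\tau)$ of $L_s$, while the projection of $\ell_s(\varepsilon^2 \tau)$
to $\E^d$ tends to the interior point $u$ of $U$. So for small $\varepsilon$, the
line $\ell_s$ meets the interiors of the sets of the second kind, in the order
induced by $L_s$. Thus the order induced by $\ell_s$ determines both $\ell$ and
$s$. We have added $2k$ sets and multiplied the number of lines by $k^2$, which
proves~(i).

The new crossing points are $(u + \varepsilon s e_d, 0)$. For small $\varepsilon$
their convex hull lies in $U \times \{0\}$ and in $\{x_1 = 0\}$. It therefore
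misses the sets of the first kind. It also misses those of the second kind, on
which $x_1 > 0$. This proves~(ii).
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{th:main}]
We apply Lemma~\ref{le:induction} with $k = \lfloor n/(2d-3) \rfloor$. To obtain
exactly $n$ sets, we add large discs in distinct, distant hyperplanes
$x_1 = \text{const}$, each meeting all the chosen lines. A geometric permutation
accounts for at most two of the $k^{2d-3}$ orders.
\end{proof}

\section{An upper bound via planar sections}\label{se:upper}

Let $K_1, \ldots, K_n$ be pairwise disjoint convex sets in $\E^d$, $d \ge 3$, and
set $r := d-2$. For each geometric permutation we fix one transversal, and on it
one point of each $K_i$. After replacing $K_i$ by the convex hull of its chosen
points, we can assume that the sets are compact. Let $t$ be a linear form which
is constant on none of the chosen lines. We normalize their direction vectors $v$
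by $t(v) = 1$, which also orients them. In this section, \emph{transversal} always
means one of these oriented lines.

\subsection{Sign vectors}

For $i<j$ choose an affine function $\varphi_{ij}$ which is negative on $K_i$ and
positive on $K_j$, and set $\varphi_{ji} := -\varphi_{ij}$. Let $\psi_{ij}$ be the
linear part of $\varphi_{ij}$. For an unordered pair $p = \{i,j\}$ with $i<j$ we
also write $\varphi_p$ and $\psi_p$. Since strict separation is an open
condition, we can assume that any $d$ or fewer of the forms $\psi_p$ are linearly
independent. For a transversal with direction $v$ we have $\psi_{ij}(v) \neq 0$,
and
\[
  K_i \text{ precedes } K_j \quad \Longleftrightarrow \quad \psi_{ij}(v) > 0 \, .
\]
The \emph{sign vector} of the transversal consists of the signs of the $N$
numbers $\psi_p(v)$. Different geometric permutations give different sign
vectors.

The following lemma is a version of the observation on popular vertices in
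\cite{rks}.

\begin{lemma}\label{le:stab}
Let $p_1, \ldots, p_k$ be pairs, and let $f$ be an index contained in none of
them. Suppose that a collection of transversals realizes all $2^k$ sign patterns
on $p_1, \ldots, p_k$, and that for each $a \in p_1 \cup \cdots \cup p_k$ the sign
of the pair $\{f,a\}$ is the same on all of them. Then $K_f$ contains a common
zero of $\varphi_{p_1}, \ldots, \varphi_{p_k}$.
\end{lemma}

\begin{proof}
The two sets of the pair $p_i$ occur in both orders, while the position of $K_f$
relative to each of them is fixed. So either $K_f$ precedes both sets on all the
transversals, or it follows both on all of them. Consider a point of $K_f$ on one
of the transversals, with direction $v$. Along this line $\varphi_{p_i}$ vanishes
between the two sets. Hence, at our point it has the sign of $-\psi_{p_i}(v)$ in
the first case and the sign of $\psi_{p_i}(v)$ in the second. Therefore the image
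of $K_f$ under $(\varphi_{p_1}, \ldots, \varphi_{p_k})$ meets all open orthants,
and Lemma~\ref{le:orthant} applies.
\end{proof}

A \emph{ranking} is a linear order on $[n]$; it is unrelated to the orders induced
by transversals. Given a ranking, we order the $N$ pairs lexicographically, first
by their earlier member and then by their later member.

For a nonempty set $T$ of pairs, consider a sign vector $\sigma$ on those pairs
which come before all pairs of $T$. We say that $\sigma$ belongs to $\Sigma_T$ if
each of the $2^{|T|}$ sign patterns on $T$ is realized by a transversal whose sign
vector begins with $\sigma$. These transversals are the \emph{witnesses} of
$\sigma$. Let $\Sigma_\emptyset$ be the set of the sign vectors of all
transversals. The next step is the usual induction behind the Sauer--Shelah lemma
(cf.\ \cite{ars}).

\begin{lemma}\label{le:tree}
For every ranking,
\[
  |\Sigma_\emptyset| \ \le \ \sum_{i=0}^{r-1} \binom{N}{i} + \sum_{|T| = r} |\Sigma_T| \, .
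\]
\end{lemma}

\begin{proof}
Regard the elements of $\Sigma_T$ as the leaves of the binary tree formed by their
initial segments. The number of leaves is at most one more than the number of
nodes with two children. A node which branches at the pair $p$ is an element of
$\Sigma_{T \cup \{p\}}$. Hence,
$|\Sigma_T| \le 1 + \sum_p |\Sigma_{T \cup \{p\}}|$, where $p$ runs over the pairs
before all pairs of $T$. Starting from $T = \emptyset$, we apply this inequality
$r$ times.
\end{proof}

It remains to show that, for a random ranking, each term $|\Sigma_T|$ with $|T|=r$
has expectation $O(n)$.

\subsection{Jumps in a planar section}

Fix a set $T$ of $r$ pairs, and let $A \subset [n]$ be the union of these pairs.
The equations $\varphi_p = 0$, $p \in T$, define a two-dimensional plane $H$.
If $\sigma \in \Sigma_T$, then by Lemma~\ref{le:orthant} the convex hull of the
directions of its witnesses contains a vector $v_\sigma$ with
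\begin{equation}\label{eq:vsigma}
  t(v_\sigma) = 1 \qquad \text{and} \qquad \psi_p(v_\sigma) = 0 \, , \quad p \in T \, .
\end{equation}
So if $t$ is constant on $H$, then $\Sigma_T$ is empty for every ranking. We can
therefore assume that $H$ carries affine coordinates $(t,h)$. The words
\emph{above}, \emph{below}, and \emph{slope} refer to these coordinates. Nothing
in the rest of this subsection depends on the ranking.

The solutions of \eqref{eq:vsigma} are the directions $(1,x)$ in $H$, $x \in \R$.
We write $\psi_{ij}(x)$ for the value of $\psi_{ij}$ at this direction; it is an
affine function of $x$. By linear independence, for pairs outside $T$ none of
these functions vanishes identically, and no two different pairs have a common
root. If $\{i,j\} \notin T$ and $\psi_{ij}$ has a root, then
\[
  \lambda_{ij} \ := \ H \cap \{ \varphi_{ij} = 0 \}
\]
is a line whose slope is this root. If $\psi_{ij}$ is decreasing, then
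$\varphi_{ij}$ decreases with $h$. In this case $K_i \cap H$ lies strictly above
$\lambda_{ij}$, and $K_j \cap H$ lies strictly below it.

\begin{lemma}\label{le:wedge}
Let $\mu$ and $\mu'$ be lines in $H$ with slopes $x < x'$, and let $i \neq j$.
Suppose that $K_j \cap H$ has a point weakly above $\mu$ and weakly below $\mu'$,
and that $K_i \cap H$ has a point weakly below $\mu$ and weakly above $\mu'$.
Then $\psi_{ij}(x) > 0$ or $\psi_{ij}(x') > 0$.
\end{lemma}

\begin{proof}
Call the two points $q_j$ and $q_i$, let $o$ be the intersection point of the
lines, and let $C$ be the cone spanned by $(1,x)$ and $(1,x')$. Then
$q_j \in o + C$ and $q_i \in o - C$. Hence,
$q_j - q_i = \alpha (1,x) + \beta (1,x')$ with $\alpha, \beta \ge 0$, and
\[
  0 \ < \ \varphi_{ij}(q_j) - \varphi_{ij}(q_i)
  \ = \ \alpha \psi_{ij}(x) + \beta \psi_{ij}(x') \, . \qedhere
\]
\end{proof}

The next definition describes what happens in $H$ when one set moves past a block
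of other sets. Let $S \subset [n] \setminus A$, $c \in S$, and
$\emptyset \neq B \subset S \setminus \{c\}$. We call $(c,B)$ a \emph{forward jump
in $S$}, with \emph{mover} $c$ and \emph{block} $B$, if there is an interval
$I \subset \R$ such that
\begin{enumerate}
\item[(a)] for each $e \in B$, the function $\psi_{ce}$ is decreasing and has its
  root in $I$;
\item[(b)] for distinct $i,j \in S \setminus \{c\}$, the function $\psi_{ij}$ has no
  root in $I$;
\item[(c)] for each $e \in B$, the section $K_e \cap H$ is nonempty, and the line
  $\lambda_{ce}$ meets $K_f$ for all $f \in S \setminus (B \cup \{c\})$.
\end{enumerate}
A \emph{backward jump} is defined in the same way, with increasing functions
in~(a). Let $J(S,c)$ be the largest number of jumps in $S$ with mover $c$ and
pairwise disjoint blocks.

\begin{lemma}\label{le:jumps}
For every $S \subset [n] \setminus A$ we have $\sum_{c \in S} J(S,c) \le 8 |S|$.
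\end{lemma}

\begin{proof}
The reflection $h \mapsto -h$ exchanges forward and backward jumps. So it suffices
to show that a collection of forward jumps, in which blocks with the same mover
are disjoint, has at most $4|S|$ members.

For each jump $(c,B)$ of the collection, choose one $e \in B$ and consider the
line $\lambda_{ce}$. Different jumps give different pairs $\{c,e\}$, because the
blocks of $c$ are disjoint and $\psi_{ce}$, $\psi_{ec}$ cannot both be decreasing.
Hence, the lines have different slopes. We number the jumps by increasing slope
and denote their data by $c_s$, $B_s$, $I_s$, $e_s$, $\lambda_s$, with slopes
$x_1 < x_2 < \cdots$. Note that $x_s \in I_s$ and that $K_{c_s} \cap H$ lies above
$\lambda_s$.

First we show that the sequence of movers has no subsequence $a,b,a,b$ with
$a \neq b$. Let $c \neq c'$ be two indices, named so that $\psi_{cc'}$ is
nonincreasing. By~(a), $c$ belongs to no block of $c'$. It suffices to exclude
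$s < s' < s''$ with $c_s = c_{s''} = c$ and $c_{s'} = c'$. We claim that the jumps
$s$ and $s'$ force
\begin{equation}\label{eq:negative}
  \psi_{cc'}(x_{s'}) \ < \ 0 \, .
\end{equation}
If $c' \notin B_s$, then by~(c) the set $K_{c'}$ has a point on $\lambda_s$, and
this point lies above $\lambda_{s'}$. Likewise, $K_c$ has a point on $\lambda_{s'}$,
which lies above $\lambda_s$. By Lemma~\ref{le:wedge}, $\psi_{cc'}$ is negative at
$x_s$ or at $x_{s'}$, and \eqref{eq:negative} follows by monotonicity. If
$c' \in B_s$, then $\psi_{cc'}$ is decreasing with root in $I_s$. The number
$x_{s'}$ is the root of the pair $\{c', e_{s'}\} \subset S \setminus \{c\}$, so
$x_{s'} \notin I_s$ by~(b). Since $x_{s'} > x_s$, it lies to the right of $I_s$,
and again \eqref{eq:negative} holds.

The same two cases apply to the jumps $s'$ and $s''$. If $c' \notin B_{s''}$, then
Lemma~\ref{le:wedge} shows that $\psi_{cc'}$ is positive at $x_{s'}$ or at
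$x_{s''}$. If $c' \in B_{s''}$, then $x_{s'}$ lies to the left of $I_{s''}$, which
contains the root of $\psi_{cc'}$. In both cases $\psi_{cc'}(x_{s'}) > 0$,
contradicting \eqref{eq:negative}.

Next we select an element of each block by a lower envelope, as in the planar
theory \cite{edelsbrunner-sharir}. Every nonempty section $K_i \cap H$, $i \in S$,
has an upper supporting line of slope $x_s$. Let $\mu_s$ be the lowest of these
lines, and let $f_s$ be an index for which it is attained. The section
$K_{e_s} \cap H$ is nonempty and lies strictly below $\lambda_s$. Hence, $\mu_s$ and
$K_{f_s} \cap H$ lie strictly below $\lambda_s$ as well. This excludes $f_s = c_s$,
and by~(c) we obtain $f_s \in B_s$.

Suppose that $s < s'$ and $i = f_s \neq f_{s'} = j$. The section $K_j \cap H$ lies
weakly below $\mu_{s'}$, and by the choice of $\mu_s$ it has a point weakly above
$\mu_s$. Likewise, $K_i \cap H$ lies weakly below $\mu_s$ and has a point weakly
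above $\mu_{s'}$. By Lemma~\ref{le:wedge}, $\psi_{ij}$ is positive at $x_s$ or at
$x_{s'}$. Apply this to the three successive steps of a subsequence $i,j,i,j$ of
$(f_s)$. It shows that $\psi_{ij}$ takes a positive, a negative, and a positive
value, in this order, which is impossible for an affine function. So there is no
such subsequence.

If $c_s = c_{s+1}$, then $B_s$ and $B_{s+1}$ are disjoint, so $f_s \neq f_{s+1}$.
Thus at each step one of the two sequences $(c_s)$ and $(f_s)$ changes. By
Proposition~\ref{pr:ds}, there are at most $1 + 2(2|S|-2) \le 4|S|$ jumps.
\end{proof}

\subsection{Random rankings}

We now express $|\Sigma_T|$ in terms of jumps. The final averaging step is an
instance of backwards analysis \cite{seidel}.

\begin{lemma}\label{le:expectation}
Let $|T| = r$. For a uniformly random ranking, the expectation of $|\Sigma_T|$ is
at most $1 + (2r+8)n$.
\end{lemma}

\begin{proof}
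First fix a ranking. Let $i_1, i_2, \ldots$ be the indices outside $A$ in the order
of the ranking, and let $R = \{i_1, \ldots, i_m\}$ consist of those which are ranked
before all elements of $A$. The elements of $\Sigma_T$ are sign vectors on the
pairs that come before $T$. These are all pairs which meet $R$, and possibly some
pairs containing the earliest element of $A$. For each $k$ set
\[
  R_k := \{ i_1, \ldots, i_{\min\{k-1,m\}} \} \, , \qquad S_k := R_k \cup \{i_k\} \, .
\]
We claim that
\begin{equation}\label{eq:count}
  |\Sigma_T| \ \le \ 1 + 2rn + \sum_{k=1}^{n - |A|} J(S_k, i_k) \, .
\end{equation}

For $\sigma \in \Sigma_T$ write the vector $v_\sigma$ from \eqref{eq:vsigma} as
$(1,x_\sigma)$. Since it is a convex combination of directions of witnesses,
$\psi_p(x_\sigma)$ has the sign prescribed by $\sigma$ for each pair $p$ before $T$.
In particular, the numbers $x_\sigma$ are distinct. List $\Sigma_T$ by increasing
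$x_\sigma$. Along this list each pair changes its sign at most once. So there are at
most $|A| n \le 2rn$ steps in which a pair meeting $A$ changes its sign.

Consider any other step, from $\sigma$ to $\sigma'$. Some pair $\{i_k, e\}$ with
$e \in R_k$ changes its sign. Choose $k$ minimal with this property, and set
$c := i_k$. Then $\sigma$ and $\sigma'$ induce linear orders on $S_k$ which agree on
$R_k$ and differ in the position of $c$. Let $B \subset R_k$ be the set of elements
between the two positions of $c$.

We verify that $(c,B)$ is a jump in $S_k$, with $I = [x_\sigma, x_{\sigma'}]$. The
functions $\psi_{ce}$, $e \in B$, all change their sign on $I$ in the same
direction, which gives~(a). The pairs within $R_k$ have the same nonzero sign at
both ends of $I$, which gives~(b). For~(c), let $e \in B$. Since $e \in R$, the
signs of the pairs $\{e,a\}$, $a \in A$, are prescribed by $\sigma$. So
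Lemma~\ref{le:stab}, applied to $T$ and the witnesses of $\sigma$, shows that $K_e$
meets $H$. Now let $f \in R_k \setminus B$. The witnesses of $\sigma$ and $\sigma'$
together realize all sign patterns on the pairs of $T$ and the pair $\{c,e\}$. On
all of them, the pairs $\{f,a\}$ with $a \in A \cup \{c,e\}$ have fixed signs. For
$a \in A$ this holds by the choice of the step, for $a = c$ because $f \notin B$,
and for $a = e$ because $e,f \in R_k$. By Lemma~\ref{le:stab}, $K_f$ meets
$\lambda_{ce}$.

Different steps with the same $k$ give disjoint blocks, since each pair
$\{i_k,e\}$ changes its sign at most once. Hence, there are at most $J(S_k,i_k)$
such steps, and \eqref{eq:count} follows.

Now let the ranking be random, and condition on the set of ranks occupied by $A$.
This fixes $m$, while $i_1, i_2, \ldots$ is a uniformly random ordering of
$[n] \setminus A$. Given the set $S_k$, the index $i_k$ is therefore uniformly
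distributed in $S_k$. By Lemma~\ref{le:jumps}, the expectation of $J(S_k,i_k)$ is
at most $8$. Together with \eqref{eq:count}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{th:main}]
The number of geometric permutations equals $|\Sigma_\emptyset|$, which does not
depend on the ranking. We take expectations in Lemma~\ref{le:tree} and apply
Lemma~\ref{le:expectation} to each of the $\binom{N}{r}$ sets $T$. Since $r = d-2$
and $2r+8 = 2d+4$, this gives the stated bound.
\end{proof}

\end{document}
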